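\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cond}[theorem]{Condition}

\setlist[enumerate,1]{label=(\roman*)}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
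\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title{Standard models of del Pezzo surfaces in all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth del Pezzo surface over the function field of an excellent Dedekind scheme with algebraically closed residue fields has a standard model in the sense of Corti. There is no restriction on the degree or on the characteristic, which may be mixed. In degree one the residue fields may be arbitrary, so that Corti's conjecture holds over every excellent Dedekind scheme, for instance over $\ZZ$. In low degree the models are explicit weighted complete intersections. They are found by maximizing a lattice of anticanonical sections and then running Tate's algorithm with polynomial coefficients.
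\end{abstract}

\maketitle

\section{Introduction}

This article continues the work of Corti \cite{Corti} and of Abban, Fedorchuk and Krylov \cite{AFK} on integral models of del Pezzo surfaces. Corti introduced standard models, constructed them over complex curves in degree at least two, and conjectured their existence in degree one. The conjecture was proved in \cite{AFK} for curves over algebraically closed fields of characteristic different from $2$ and $3$.

The existence of standard models in positive characteristic is posed as \cite[Question 1.4]{Kitagawa}. Corti himself asked for distinguished models over arbitrary discrete valuation rings, including residue characteristic $2$ and $3$ \cite[1.23]{Corti}. We answer the first question completely. We answer the second for del Pezzo surfaces of degree one, and for all del Pezzo surfaces if the residue field is algebraically closed.

\subsection{Standard models}

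Let $\mathcal S$ be a connected excellent Dedekind scheme with function field $K$, and let $X$ be a smooth del Pezzo surface of degree $d$ over $K$. Put $n_1=6$, $n_2=2$, and $n_d=1$ for $d\geq 3$. Following \cite[Definitions 1.8 and 1.13]{Corti}, a \emph{standard model} of $X$ is a normal, flat, projective $\mathcal S$-scheme $\X$ with generic fiber $X$ such that
\begin{enumerate}[(a)]
\item $\X$ has terminal singularities,
\item every fiber is reduced and irreducible over its residue field,
\item $-n_dK_{\X}$ is Cartier and relatively very ample.
\end{enumerate}
No extension of $K$ is allowed.

\subsection{The existence theorem}

Our main result is as follows.

\begin{theorem}\label{thm:main}
The surface $X$ has a standard model over $\mathcal S$ in each of the following cases.
\begin{enumerate}
\item The degree $d$ is equal to $1$.
\item The residue fields at the closed points of $\mathcal S$ are algebraically closed.
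\end{enumerate}
\end{theorem}

The residue fields in (i) may be finite or imperfect. In particular, a del Pezzo surface of degree one over a number field has a standard model over the ring of integers. Over the completed local rings of $\mathcal S$, the model in (i) is a sextic in $\PP(1,1,2,3)$, or a complete intersection of type $(3,6)$ in $\PP(1,1,2,3,3)$ or of type $(2,6)$ in $\PP(1,1,2,2,3)$.

To prove (i) we choose integral equations for which the lattice of anticanonical sections is as large as possible. This gives a Weierstrass fibration over the projective line. Call a closed point of this line \emph{critical} if the Weierstrass equation stops being minimal when the point is blown up. If there is no critical point, then only singularities over the generic point of the special fiber have to be removed, and Tate's algorithm does this with coordinates of degree at most three.

A rational point is never critical, so this finishes the proof if the residue field is algebraically closed. In general there can be critical points of higher degree, and then we construct a model whose whole special fiber lies over one of them. The simplest example is $y^2=x^3+p^5q(u,v)$ over $\QQ_p$, where the sextic $q$ is irreducible modulo $p$. Its standard model is $py^2=px^3+q(u,v)$.

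\subsection{Relation with earlier work, and remaining cases}

Over a curve defined over an algebraically closed field of characteristic $p>0$, Theorem \ref{thm:main} was known for $d=3$ \cite{Kollar97}, for $d=2$ and $p\neq 2$, for $d=1$ and $p\neq 2,3$ \cite{AFK}, and for $d=4$ and $p\neq 2$ \cite{Kitagawa}. Loginov \cite{Loginov} constructed Gorenstein canonical models of degree one in characteristic zero. The case of cubic surfaces is in substance due to Corti and Koll\'ar. We include a short proof because our induction on the degree starts there.

Minimizing a discriminant is Koll\'ar's method \cite{Kollar97}, and the idea of adding one generator and one equation comes from \cite{AFK}. Discrepancies of the anticanonical system are used in \cite{Alexeev} and \cite{Corti}. The reduction of the case $d\geq 4$ to cubic surfaces is also Corti's; we replace his use of the minimal model program by unprojection. That inversion of adjunction could help to extend \cite{AFK} was pointed out in \cite{Kollar21}.

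The hypothesis in (ii) cannot simply be dropped: according to \cite[Remarks 1.12 and 2.10]{Corti}, there are cubic surfaces without a standard model when the residue field is not algebraically closed. For $d\geq 2$ we make no claim about such residue fields.

\subsection*{Structure of the paper}
Section \ref{sec:local} contains local results on Weierstrass equations and double points. Optimal lattices are introduced in Section \ref{sec:lattices}. In Section \ref{sec:tate} we construct standard models for $d\leq 2$ under a condition on discrepancies. Parts (i) and (ii) of Theorem \ref{thm:main} are proved in Sections \ref{sec:one} and \ref{sec:higher}.

\subsection*{Conventions}
The surface $X$ extends to a smooth family of del Pezzo surfaces outside finitely many points of $\mathcal S$. Over the completed local rings at these points, our models are defined by graded subrings of the anticanonical ring which are lattices in each degree. Such lattices descend from the completion and can be glued. Conditions (a)--(c) descend as well, since the completion map is regular. \emph{We therefore assume that $\mathcal S=\Spec\OO$, where $\OO$ is a complete discrete valuation ring} with uniformizer $\pi$, valuation $\val$ and residue field $k$. A bar denotes reduction.

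Singular means not regular. Canonical sheaves are taken relative to $\OO$, and $a(E,\Y)$ is the discrepancy of a divisor $E$ over $\Y$, as in \cite{Kollar13}. For a local ring $(A,\m)$ and indeterminates $\tau$ we put $A(\tau)=A[\tau]_{\m A[\tau]}$. A divisor and its discrepancy are preserved by this base change. We often use that a prime ideal $\p$ generated by a regular sequence satisfies $\p^{(2)}=\p^2$. Hence a hypersurface $F=0$ is singular at such a prime if and only if $F\in\p^2$.

\section{Weierstrass equations and double points}\label{sec:local}

Unless stated otherwise, the residue fields in this section are arbitrary.

\subsection{Translations}

A \emph{Weierstrass equation} over a ring is a polynomial
\[
W=y^2+a_1xy+a_3y-x^3-a_2x^2-a_4x-a_6 .
\]
A \emph{translation} $\gamma=(\gamma_1,\gamma_2,\gamma_3)$ is the substitution $x\leftarrow x+\gamma_2$, $y\leftarrow y+\gamma_1x+\gamma_3$. It produces a Weierstrass equation $W^\gamma$. Its coefficient $a_i^\gamma$ is a polynomial of weight $i$ in the $a_j$ and $\gamma_j$, where the index is the weight. We will need
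\begin{equation}\label{eq:formulas}
\begin{aligned}
a_3^\gamma&=a_3+\gamma_2a_1+2\gamma_3,\\
a_4^\gamma&=a_4-\gamma_1a_3+2\gamma_2a_2-(\gamma_3+\gamma_1\gamma_2)a_1+3\gamma_2^2-2\gamma_1\gamma_3,\\
a_6^\gamma&=a_6+\gamma_2a_4+\gamma_2^2a_2+\gamma_2^3-\gamma_3a_3-\gamma_3^2-\gamma_2\gamma_3a_1 .
\end{aligned}
\end{equation}
We write $W_\infty=y^2-x^3$. If $\nu:L^\times\to\ZZ$ is a valuation of a field $L$, we put $\nu(W)=\min\nu(a_i)/i$ and $\nu(\gamma)=\min\nu(\gamma_i)/i$.

\begin{lemma}\label{lem:translation}
Let $W$ and $\gamma$ be defined over $L$.
\begin{enumerate}
\item We have $\nu(\gamma)\geq\min\{\nu(W),\nu(W^\gamma)\}$.
\item Let $A\subset L$ be a subring such that $\gr_\nu A$ is integrally closed in $\gr_\nu L$, and let $c\in\ZZ$. If $W$ is defined over $A$ and $\nu(W^\gamma)\geq c$, then $\nu(W^{\gamma'})\geq c$ for a translation $\gamma'$ over $A$.
\end{enumerate}
\end{lemma}

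\begin{proof}
Over a field, only the zero translation fixes $W_\infty$, because it has to fix the cusp and its tangent. So the coefficients of $W_\infty^\gamma$ generate an ideal of $\ZZ[\gamma_1,\gamma_2,\gamma_3]$ with radical $(\gamma_1,\gamma_2,\gamma_3)$. By the graded Nakayama lemma, the $\gamma_i$ are integral over the ring generated by these coefficients.

If $\nu(W),\nu(\gamma)\geq m$, let $\ini W$ and $\ini\gamma$ be given by the classes of $a_i$ and $\gamma_i$ in degree $im$ of $\gr_\nu L$. Then $\ini(W^\gamma)=(\ini W)^{\ini\gamma}$. If (i) were false, the choice $m=\nu(\gamma)$ would give a nonzero translation fixing $W_\infty$.

For (ii), suppose that $m=\nu(W)<c$. By (i) we have $\nu(\gamma)\geq m$, and $(\ini W)^{\ini\gamma}=W_\infty$. Hence the inverse of $\ini\gamma$, and so $\ini\gamma$ itself, has entries in $\gr_\nu A$. Lift it to a translation $\gamma'$ over $A$. Then $\nu(W^{\gamma'})>m$. These values lie in $\frac1{12}\ZZ\cup\{\infty\}$, so we reach $c$ after finitely many steps.
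\end{proof}

The step in (ii), where a cuspidal initial form is removed by a translation, is the one used to improve coordinates at a cusp in \cite[Lemma 4.2]{Wewers}. Compare also \cite{Hironaka}.

\subsection{Double covers}

The next lemma bounds the degree of the coordinates that we will have to adjoin.

\begin{lemma}\label{lem:double}
Let $B$ be a polynomial ring over a field in two or three variables of positive degrees. Let $F\in B[y]$ be irreducible, homogeneous and monic quadratic in $y$, with $\deg y=m$. Then every singular prime of height one of $B[y]/(F)$ has the form $(g,y-A)$, where $g\in B$ is irreducible and homogeneous of degree at most $m$, and $A\in B_m$.
\end{lemma}

\begin{proof}
Let $\tilde B$ be the normalization of $B[y]/(F)$. At primes of $B$ of height at most two, $\tilde B$ is free and $1$ is part of a basis. So $\tilde B/B$ is free of rank one if $\dim B=2$. The same holds if $\dim B=3$, because $\tilde B$ is reflexive and the punctured spectrum $V$ of $B$ has $\operatorname{Pic}V=0$ and $H^1(V,\OO_V)=0$. Hence $\tilde B=B\oplus By'$ with $y'$ homogeneous of degree $\geq 0$. Write $y=hy'+A$. A singular prime of height one contains an irreducible factor $g$ of $h$. It contains $y-A$ as well, since $(y-A)^2$ is divisible by $h$ in $B[y]/(F)$.
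\end{proof}

In particular, a singular point of a reduced plane conic is rational, and the conic is a cone with this vertex.

\subsection{Criteria for positive discrepancy}

We use the following case of inversion of adjunction, which holds in all characteristics.

\begin{theorem}[{\cite[Corollary 10]{Kollar21}}]\label{thm:inversion}
Let $\Y$ be a normal excellent scheme of dimension three, and let $S$ be a reduced divisor with normalization $\tilde S$ such that $K_\Y+S$ is Cartier. If $(\tilde S,\operatorname{Diff}_{\tilde S}0)$ is klt, then $(\Y,S)$ is plt near $S$.
\end{theorem}

Discrepancies of $(\Y,S)$ are integers. So the conclusion gives $a(E,\Y,S)\geq 0$ for every exceptional divisor $E$ whose center meets $S$. If $S$ is Cartier, this means $a(E,\Y)\geq\ord_E(S)$.

Recall that the minimal Weierstrass model of an elliptic curve over a discrete valuation ring is normal and has canonical singularities: it is a crepant contraction of the minimal regular model \cite[\S 9.4, Theorem 4.35 and Corollary 4.37]{Liu}.

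\begin{lemma}\label{lem:weierstrass}
Let $(A,\m)$ be a two-dimensional regular local ring, essentially of finite type over $\OO$. Let $W$ be a Weierstrass equation over $A$ with nonzero discriminant which is minimal for the valuation $\ord_\m$. Then the projective Weierstrass fibration $\W\to\Spec A$ is normal and canonical, and $a(E,\W)>0$ for every $E$ with center over $\m$.
\end{lemma}

\begin{proof}
Let $\m=(p_1,p_2)$. The ring $A(\tau)/(p_1-\tau p_2)$ is the valuation ring of $\ord_\m$. So the Cartier divisor $p_1=\tau p_2$ on $\W_{A(\tau)}$ is a minimal Weierstrass model. It contains all closed points. Hence $\W$ is normal, and Theorem \ref{thm:inversion} applies.
\end{proof}

The remaining two lemmas are forms of the usual recognition of Du Val singularities; compare \cite[\S 24]{Lipman69}. Let $(A,\m)$ be an excellent regular local ring with regular parameters $u_1,\dots,u_r,x,y$, where $r\in\{1,2\}$. For the moment a bar means reduction of coefficients modulo $\m$. Give $u_i,x,y$ the weights $1,2,3$, and let $J$ be generated by the monomials in $y\m^2+\m^4$ of weight at least $6$. We say that $F\in\m^2$ has type A, D or E if the corresponding condition holds for suitable parameters.
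\begin{itemize}
\item[(A)] The quadratic part of $F$ is not a scalar multiple of a square.
\item[(D)] $F\equiv y^2+c\bmod y\m^2+\m^4$, where $c$ is a cubic form in $x$ and the $u_i$, and $\bar c$ is not a scalar multiple of a cube.
\item[(E)] $F\equiv y^2+\varepsilon x^3+g_2y+g_4+g_3x+g_5\bmod J$, where $\varepsilon$ is a unit and $g_j$ is a form of degree $j$ in the $u_i$. Moreover, either $y^2+\bar g_2y+\bar g_4$ is not a square, or $g_2=g_4=0$ and $(\bar g_3,\bar g_5)\neq 0$.
\end{itemize}

\begin{lemma}\label{lem:ADE}
If $r=1$, $A/(F)$ is normal and $F$ has type A, D or E, then $A/(F)$ is canonical.
\end{lemma}

\begin{proof}
Blowing up a double point is crepant. We show that the blow-up is normal and that its singular points again have type A, D or E. This suffices, as the process ends with a regular surface \cite{Lipman78}.

In type A the exceptional curve is a reduced conic, so the blow-up is normal. A singular point must be the vertex of the conic, and it has type A.

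In types D and E, put $u=u_1$, and put $c=\varepsilon x^3$ in type E. The chart $x\leftarrow ux$, $y\leftarrow uy$ has an equation
\[
F_1=y^2+u\,(c(1,x)+\alpha y+\beta u).
\]
So the singular points lie over zeros of $\bar c$, and the blow-up is normal. At a simple irreducible factor $\phi$ of $\bar c$, the quadratic part contains $u\phi$ but not $\phi^2$; this is type A. At a double factor, say $x$, we have $F_1=y^2+u(\varepsilon x^2+\alpha y+\beta u)$. If this is not of type A, a substitution $y\leftarrow y+\lambda u$ makes $\alpha$ and $\beta$ vanish at the point. The cubic term is then $u(\varepsilon x^2+u\ell)$ with $\ell$ linear, which gives type D.

In type E the point to be considered is the origin, where
\[
F_1\equiv y^2+g_2uy+g_4u^2+u^2(g_3x+g_5u)+\varepsilon ux^3 \bmod J' .
\]
Here $g_j$ stands for its coefficient, and $J'$ is defined like $J$ with $x$ and $u$ interchanged. The first alternative in (E) gives type A. The second gives type D if $\bar g_3\neq0$, and type E, with $x$ and $u$ interchanged, if $\bar g_3=0$.
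\end{proof}

\begin{lemma}\label{lem:cDV}
Let $r=2$, let $A/\m$ be algebraically closed, and let $\Y=\Spec A/(F)$ be normal of dimension three. Then at least one of the following holds.
\begin{enumerate}
\item $\Y$ is canonical, and $a(E,\Y)>0$ for every $E$ with center $\m$.
\item There are regular parameters with weights $(1,1,1,1)$, $(1,1,1,2)$ or $(1,1,2,3)$ for which $F$ has order at least $3$, $4$ or $6$, respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $F\in\m^2$ and that (ii) fails. If $F$ is not of type A, then $F\equiv y^2+c$ modulo $y\m^2+\m^4$ with $\bar c\neq 0$. If it is not of type D either, we may take $c=x^3$, and $F$ has the shape displayed in (E). If $y^2+\bar g_2y+\bar g_4$ is a square, we add a quadratic form in the $u_i$ to $y$ and achieve $g_2=g_4=0$. Then $(\bar g_3,\bar g_5)\neq0$, as (ii) fails. So $F$ has one of the three types.

Let $S\subset\Y_{A(\tau)}$ be the divisor $u_2=\tau_1u_1+\tau_2x+\tau_3y$. Away from the closed point, its local rings are local rings of affine spaces over $\Y$. Hence $S$ is normal. It has the same type as $F$. Indeed, a form over an algebraically closed field which is not a power of a linear form does not become one on the generic hyperplane, if there are at least three variables. In type E, the form $\bar g_j$ is replaced by $\bar g_j(1,\tau_1)u_1^j$, and this preserves both alternatives. Now (i) follows from Lemma \ref{lem:ADE} and Theorem \ref{thm:inversion}.
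\end{proof}

\section{Optimal lattices}\label{sec:lattices}

Here we define the class of equations in which we look for a standard model, and we show that they cannot be improved indefinitely. We assume that $d\leq 3$.

\subsection{Presentations}

The ring $R(X)=\bigoplus_n H^0(X,-nK_X)$ is a hypersurface ring \cite[Theorem III.3.5]{Kollar96}:
\[
\begin{array}{c|c|c|c}
d&\text{generators}&\text{their degrees}&\text{degree of the equation }F\\ \hline
1&u,v,x,y&1,1,2,3&6\\
2&x_0,x_1,x_2,y&1,1,1,2&4\\
3&x_0,x_1,x_2,x_3&1,1,1,1&3
\end{array}
\]
For $d\leq 2$ the equation contains a term $\alpha y^2$ with $\alpha\neq0$. For $d=1$ it also contains $-\beta x^3$ with $\beta\neq0$. We call $F$ \emph{monic} if these coefficients $\alpha,\beta$ are equal to $1$; for $d=3$ this is no condition.

A nonzero $s\in R(X)_1$ defines a rational $2$-form $1/s$ on $X$. Let $\Omega$ be the generator of degree one of the canonical module of $R(X)$ which induces $1/s$ on each chart $s\neq 0$.

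\begin{definition}
A \emph{presentation} consists of homogeneous generators $X_i$ of $R(X)$ and homogeneous polynomials $F_j$ over $\OO$ which generate the relations over $K$, such that
\[
\Res\frac{dX_1\wedge\dots\wedge dX_n}{\prod_jF_j}\in\OO^\times\cdot\Omega .
\]
We allow two shapes. A \emph{hypersurface presentation} is as in the table. For $d\leq2$ there may also be one further generator $z$ and one further equation $H$, both of degree $e$, where $2\leq e\leq\deg y$.

The \emph{ring} of a presentation is the $\OO$-subalgebra $R\subset R(X)$ generated by the $X_i$. Its \emph{lattice} is $\Lambda=R_1$.
\end{definition}

Replacing each $X_i$ by $c^{\deg X_i}X_i$, with $c\in K^\times$, keeps the equations and multiplies the residue by $c$. So presentations exist. We may apply graded coordinate changes over $\OO$, add a multiple of $H$ to $F$, or adjoin a generator $z=g$ with the equation $H=z-g$. Moreover, suppose that integers $w_i,\mu_j\geq0$ satisfy
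\begin{equation}\label{eq:weights}
\pi^{\mu_j}\mid F_j(\pi^{w_1}X_1,\dots,\pi^{w_n}X_n)\quad\text{for all }j .
\end{equation}
If $\sum\mu_j=\sum w_i$, then the generators $X_i/\pi^{w_i}$ and the quotients in \eqref{eq:weights} form a new presentation. We call this \emph{rescaling}. Weights that are not mentioned are zero.

\subsection{Existence of optimal lattices}

\begin{lemma}\label{lem:ACC}
\begin{enumerate}
\item The lattice of any presentation is the lattice of a monic hypersurface presentation.
\item The lattices of presentations satisfy the ascending chain condition, and so do their rings.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose there is an equation $H$. After a linear change of the two generators of degree $e$, we have $H=bz-H_0$, where $b\neq0$ and $H_0$ involves only generators of lower degree. Eliminating $z$ gives the hypersurface presentation
\begin{equation}\label{eq:eliminate}
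\begin{array}{ll}
b^3F(u,v,x/b,y/b,H_0/b)&\text{if }d=1,\ e=2,\\
b^2F(\dots,y/b,H_0/b)&\text{if }e=\deg y,
\end{array}
\end{equation}
with new generators $bx,by$ in the first case and $by$ in the second. These polynomials are integral for degree reasons, and the residue is unchanged. To make a hypersurface presentation monic, replace $x,y,F$ by $\alpha\beta x,\alpha^2\beta y,\alpha^3\beta^2F$ if $d=1$, and $y,F$ by $\alpha y,\alpha F$ if $d=2$.

(ii) In the affine space of monic equations, those defining non-smooth surfaces form an irreducible hypersurface $D=0$. Indeed, the pairs of an equation and a non-smooth point form an irreducible variety of one dimension less, and surfaces with a single node exist. We take $D$ with coefficients in $\OO$. Being irreducible, $D$ is invariant under adding lower order terms to $x$ and $y$. Under a linear substitution $h$ of the variables of degree one it is multiplied by $(\det h)^N$, for some $N>0$.

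Consider two monic presentations whose generators of degree one are related by a matrix $g$. Up to lower order terms in $x$ and $y$, their equations differ by a substitution $h=\lambda g^{-1}$, with $\lambda\in\bar K^\times$. Comparing residues gives $d\val\lambda=\val\det g$, and so $d\val\det h=\val\det g$. Hence $\val D\geq 0$ depends only on $\Lambda$, and it drops when $\Lambda$ grows. This proves the claim for lattices.

Now fix $\Lambda$. By the same comparison, the generators $x,y$ of a monic presentation are unique up to units and lower order terms. So the volume of each graded piece of its ring $R^0$ is fixed. The elements $b,\alpha,\beta$ used in (i) all divide the value of $D$. For $d=1$ this holds because $a_3,a_4,a_6$ are divisible by $\alpha\beta$, and $b$ divides the product $\alpha\beta$ of \eqref{eq:eliminate}. For $d=2$, the monic equation is divisible by $y$ modulo $\alpha$, and it is a quadratic form in $y$ and $H_0$ modulo $b$. Thus $R_n/R^0_n$ has bounded length for $n\leq3$. As $R$ is generated in these degrees, the claim for rings follows.
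\end{proof}

\begin{definition}
The lattice of a presentation is \emph{optimal} if it is not strictly contained in the lattice of another presentation.
\end{definition}

Optimal lattices exist by Lemma \ref{lem:ACC}.

\begin{lemma}\label{lem:optimal}
Consider a presentation with optimal lattice, and suppose that \eqref{eq:weights} holds with $\sum\mu_j\geq\sum w_i$. Then equality holds, and $w_i=0$ for all generators of degree one. In particular, $F\notin(\pi,H)$. For a hypersurface presentation, $\bar F$ is nonzero and has no factor of degree one.
\end{lemma}

\begin{proof}
If the inequality is strict, we rescale with smaller $\mu_j$ and obtain an equation divisible by $\pi$. Divide it by $\pi$ and replace each $X_i$ by $\pi^{-\deg X_i}X_i$. This is a presentation with a larger lattice. The second claim follows by rescaling.
\end{proof}

\subsection{Discrepancies}\label{subsec:discrepancies}

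For a lattice $\Lambda\subset R(X)_1$ and a divisor $E$ over a model of $X$, put
\[
\delta_\Lambda(E)=\max_{0\neq s\in\Lambda}\ord_E(1/s),
\]
where the order is that of a rational section of the canonical sheaf. This definition makes sense for every $d$.

Given a presentation with lattice $\Lambda$, let $\X=\Proj\OO[X_i]/(F_j)$. Let $Z\subset\X$ be the common zero locus of $\Lambda$, let $U=\X\setminus Z$, and let
\[
\varphi:U\to\PP(\Lambda)=\Proj\Sym\Lambda
\]
be the projection. Suppose that $\X$ is flat. By the condition on the residue, $1/s$ generates $\omega_U$ on the chart $s\neq0$. Hence $\delta_\Lambda(E)\leq0$ for every prime divisor $E$ on the normalization of $U$. If $U$ is normal, then $\delta_\Lambda(E)=a(E,U)$ for all $E$ over $U$.

We call a presentation \emph{prime} if $U_k$ is an integral surface and $\dim Z_k\leq1$.

\begin{lemma}\label{lem:prime}
For a prime presentation, $\X$ is flat and normal, $\X_k$ is integral, and $-n_dK_\X$ is Cartier and very ample. If the center of $E$ lies in $Z$, then $a(E,\X)>\delta_\Lambda(E)$.
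\end{lemma}

\begin{proof}
The special fiber has dimension two, so the $\bar F_j$ form a regular sequence and $\X$ is flat. The special fiber is irreducible, generically reduced and Cohen--Macaulay, hence integral. Therefore $\X$ is normal. As $Z$ has codimension at least two, $K_\X=-\operatorname{div}(s)$ for $0\neq s\in\Lambda$. The sheaf $\OO(n_d)$ is invertible and very ample on the ambient weighted projective space. Finally,
\[
a(E,\X)=\delta_\Lambda(E)+\min_{0\neq s\in\Lambda}\ord_E(\operatorname{div}s),
\]
and the minimum is positive if the center of $E$ lies in $Z$.
\end{proof}

\section{Tate's algorithm with polynomial coefficients}\label{sec:tate}

In this section $d\leq 2$, and $k$ is algebraically closed if $d=2$. We fix an optimal lattice $\Lambda$, and all presentations have this lattice. We assume the following.

\begin{cond}\label{cond}
We have $\delta_\Lambda(E)\geq0$ for all $E$. The inequality is strict if the center of $E$ on $\PP(\Lambda)$ is a closed point.
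\end{cond}

\begin{proposition}\label{prop:tate}
If Condition \ref{cond} holds, then $X$ has a standard model.
\end{proposition}

Call a presentation \emph{good} if it is prime and every singular point of $U$ lies over a closed point of $\PP(\Lambda)$. By Condition \ref{cond} and Lemma \ref{lem:prime}, a good presentation defines a standard model. The condition has a second consequence, by \S\ref{subsec:discrepancies}:
\begin{equation}\label{eq:novertical}
\text{if $\X$ is flat, no component of $U_k$ is mapped to a closed point by $\varphi$.}
\end{equation}
We find a good presentation by the substitutions of \cite{Tate}, taking care that they are polynomial and homogeneous.

Let $m=\deg y$, and let $B_0$ be $k[u,v,x]$ if $d=1$ and $k[x_0,x_1,x_2]$ if $d=2$. An irreducible form $g\in B_0$ of degree $m$ is \emph{admissible} if $d=2$, or if $d=1$ and $g\notin k[u,v]$. So $g$ is a smooth conic, or it is $ux+v^3$ in suitable coordinates. In both cases $B=B_0/(g)$ is a geometrically normal, geometrically integral $k$-algebra, and $\Proj B$ is a rational curve which is birational to its image in $\PP(\Lambda)$. A \emph{conic presentation} is a presentation with $e=m$ such that $\bar H$ is admissible.

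Proposition \ref{prop:tate} follows from Lemma \ref{lem:ACC} and the next two lemmas.

\begin{lemma}
Choose a hypersurface presentation whose ring is maximal among such presentations. Either it is good, or a conic presentation exists.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:optimal}, $\bar F$ is nonzero and has no linear factor. For $d=1$ it has no nonconstant factor in $k[u,v]$, by \eqref{eq:novertical}.

Suppose that $\bar F$ is reducible, and let $g$ be an irreducible factor of degree at most $m$. Then $g$ is admissible, or a coordinate change turns it into $x$ or $y$. In the second case we can rescale this generator with weight one, contrary to maximality. In the first case we lift $g$, adjoin $z=g$ and write $F=zg'+\pi F_1$. Rescaling with $w_z=1$ and $\mu_F=1$ gives a conic presentation.

Suppose that $\bar F$ is irreducible, so that the presentation is prime. If $\bar\alpha=0$, then $\bar F=Ly-G$ with $L,G\in B_0$. Either $L$ and $G$ are coprime, or $L=0$ and $G$ is irreducible. The singular points of $U_k$ lie over $L=G=0$, respectively over the singular points of the curve $G=0$. These are finite subsets of $\Proj B_0$, so the presentation is good.

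Finally, let $\bar\alpha\neq0$, and suppose that $U$ is singular at a point which does not lie over a closed point. It is a singular point of $U_k$ of codimension one. By Lemma \ref{lem:double} we may change $y$ so that $F\in(\pi,g,y)^2$, where $\bar g\in B_0$ is irreducible of degree at most $m$. By Lemma \ref{lem:optimal}, $g$ is not linear. If $d=1$, then $\bar g\notin k[u,v]$ by the choice of the point. If $g$ can be taken as the generator $x$, rescaling with $w_x=w_y=1$ and $\mu_F=2$ contradicts maximality. So $\bar g$ is admissible. We adjoin $z=g$, write $F$ as an element of $(\pi,z,y)^2$, and rescale with $w_y=w_z=1$ and $\mu_F=2$. The result is a conic presentation.
\end{proof}

\begin{lemma}
A conic presentation whose ring is maximal among conic presentations is good.
\end{lemma}

\begin{proof}
The image of $F$ in $B[y,z]$ is
\[
\bar F=Q(y,z)+A_1y+A_2z+A_0,
\]
where $Q$ is a quadratic form over $k$ and $A_i\in B$. It is nonzero by Lemma \ref{lem:optimal}, so $\X$ is flat. We have $\dim Z_k\leq1$. This is clear for $d=2$. For $d=1$ we have $H\in(\pi,u,v)$, so Lemma \ref{lem:optimal} with $w_u=w_v=1$ shows that $F\notin(\pi,u,v)$.

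Let $\kappa$ be the function field of $\Proj B$, and let $\Gamma\subset\AA^2_\kappa$ be the generic fiber of $U_k\to\Proj B$. The scheme $U_k$ is Cohen--Macaulay, and each of its components meets $\Gamma$ by \eqref{eq:novertical}. So it suffices to prove that $\Gamma$ is integral and that $U$ is regular along $\Gamma$. If $Q=0$, then $\Gamma$ is a line and we are done. Otherwise we may assume that $Q$ is monic in $y$. Note that changes of $y$ and $z$, including rescalings with $\mu_H=0$, do not affect $\bar H$.

If $\Gamma$ is not integral, then $\bar F$ has a homogeneous factor $y-\lambda z-A$ over the fraction field of $B$. Here $\lambda\in\kappa$ is algebraic over $k$, and $A$ is integral over $B$. Hence $\lambda\in k$ and $A\in B_m$. After changing $y$ and adding a multiple of $H$ to $F$, we have $F\in(\pi,y)$. Rescaling $y$ contradicts maximality.

If $U$ is singular at a point of $\Gamma$, then so is $\Gamma$. This point is $\kappa$-rational, and $\bar F=Q(y-A,z-A')$ with $A,A'$ of degree $m$ in the fraction field of $B$. As $\Gamma$ is integral, a root $\theta$ of $Q(y,1)$ has degree two over $k$. The element $A-\theta A'$ is a root of the monic polynomial $\bar F(y,0)$. So it lies in the normal ring $B\otimes_kk(\theta)=B\oplus\theta B$, and $A,A'\in B_m$. After changing $y,z$ and $F$ as before, we have $F\in(\pi,y,z)^2$. Rescaling with $w_y=w_z=1$ again contradicts maximality.
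\end{proof}

\section{Degree one}\label{sec:one}

We now prove Theorem \ref{thm:main} (i). Thus $d=1$, and $k$ is arbitrary.

\subsection{Critical points}

Fix an optimal lattice $\Lambda=\langle u,v\rangle$ and a monic presentation. With $t=v/u$, it becomes a Weierstrass equation $W$ over $\OO[t]$ with $\deg a_i\leq i$. Its discriminant is nonzero. Otherwise $|-K_X|$ would define a rational quasi-elliptic surface over $\bar K$. Such a surface has reducible fibers, whereas all members of $|-K_X|$ are irreducible.

\begin{definition}
A closed point $P\in\PP(\Lambda)$ is \emph{critical} if $W$ is not minimal for the valuation $\ord_P$.
\end{definition}

The canonical sheaf of the Weierstrass fibration over $\PP(\Lambda)$ is generated by $1/s$ over the chart $s\neq0$. If there is no critical point, Condition \ref{cond} therefore holds by Lemma \ref{lem:weierstrass}, and Proposition \ref{prop:tate} gives a standard model. It remains to treat critical points.

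After a change of $u,v$, a given closed point is $P=(\pi,q)$, where $q\in\OO[t]$ is monic of degree $e$ and $\bar q$ is irreducible. Put
\[
z=q/\pi,\qquad T=\OO[t,z]\subset K[t],\qquad k'=k[t]/(\bar q).
\]
Then $T=\{f\in K[t]\mid\ord_Pf\geq0\}$ and $T/\pi T=k'[z]$. The elements $t^iz^j$ with $i<e$ form an $\OO$-basis of $T$, and their degrees in $t$ are distinct. Let $T_n$ be the submodule of elements of degree at most $n$. Then
\begin{equation}\label{eq:denominator}
\pi^{\lfloor n/e\rfloor}T_n\subset\OO[t].
\end{equation}

A \emph{$q$-equation} is an equation for $X$, in generators $u,v,x,y$, of the form
\[
F=y^2+a_1xy+a_3y-\beta x^3-a_2x^2-a_4x-a_6,\qquad a_i\in T_i,\quad\beta\in\OO,
\]
such that $\Res(du\wedge dv\wedge dx\wedge dy/\pi F)\in\OO^\times\Omega$. We pass freely between forms and their values at $u=1$. By Lemma \ref{lem:optimal}, applied to $\pi F$,
\begin{equation}\label{eq:notintegral}
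\text{the coefficients of a $q$-equation never all lie in $\OO[t]$.}
\end{equation}
There is no $q$-equation with $e=1$, since it would be a presentation with lattice $\langle u,z\rangle$. For $e\in\{2,3\}$, a $q$-equation and $H=\pi z-q$ form a presentation with lattice $\Lambda$.

\begin{lemma}\label{lem:qequation}
\begin{enumerate}
\item The equation $W$ is minimal for the Gauss valuation of $K(t)$.
\item If $P=(\pi,q)$ is critical, then there is a $q$-equation with $\beta=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with (ii). Put $\nu=\ord_P$, and let $W'$ be the equation satisfied by $x/\pi^2$ and $y/\pi^3$. Its coefficients are $a_i/\pi^i$, and $\pi W'$ has the required residue. By assumption $\nu(W'^\gamma)\geq0$ for a translation $\gamma$ over $K(t)$. The ring $\gr_\nu K[t]=k'[z][\pi^{\pm1}]$ is integrally closed in $k'(z)[\pi^{\pm1}]$. By Lemma \ref{lem:translation} (ii) we can take $\gamma$ over $K[t]$. Then $W'^\gamma$ is defined over $T$.

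We apply the same lemma to $W'^\gamma$, with the valuation $-\deg$, the ring $T$ and $c=-1$. The graded ring is $\OO[t,t^e/\pi]$, which is normal, and the translate $W'$ satisfies $\deg a_i\leq i$. So we can choose $\gamma$ over $K[t]$ such that the coefficients of $W'^\gamma$ lie in the $T_i$. By Lemma \ref{lem:translation} (i) we have $\deg\gamma_i\leq i$. Hence $\gamma$ is a graded change of generators of $R(X)$, and $W'^\gamma$ is a $q$-equation.

If (i) were false, the same argument with $\OO[t]$ in place of $T$ would give a presentation $\pi W'^\gamma$ which is divisible by $\pi$. This contradicts Lemma \ref{lem:optimal}.
\end{proof}

By Lemma \ref{lem:prime}, the next two lemmas complete the proof of Theorem \ref{thm:main} (i).

\begin{lemma}\label{lem:baselocus}
For a prime presentation with lattice $\Lambda$, we have $\delta_\Lambda(E)\geq0$ whenever the center of $E$ lies in $Z$.
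\end{lemma}

\begin{lemma}\label{lem:critical}
If there is a critical point, then there is a prime presentation with lattice $\Lambda$ for which $U$ is terminal.
\end{lemma}

\subsection{Proof of Lemma \ref{lem:baselocus}}

Let $S$ be the divisor $v=\tau u$ on $\X_{\OO(\tau)}$. It contains the preimage of $Z$ but not the special fiber. So $S$ is a prime divisor, and its generic fiber is the elliptic curve $W$, with $t=\tau$. The form $\eta=1/(v-\tau u)$ trivializes $\omega(S)$. Its residue along $S$ is, up to a unit, the invariant differential of $W$.

The discrepancy of a divisor over $(\tilde S,\operatorname{Diff}_{\tilde S}0)$ is the order of this residue along the divisor \cite[\S 4.1]{Kollar13}. By Lemma \ref{lem:qequation} (i), this order is also a discrepancy of a minimal Weierstrass model, so it is nonnegative. By Theorem \ref{thm:inversion}, $\eta$ has nonnegative order along the base change of $E$. Since $\tau$ is an indeterminate, this order is $\delta_\Lambda(E)$. \qed

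\subsection{Proof of Lemma \ref{lem:critical}: points of large degree}

Choose $q$ of smallest degree $e$ such that a $q$-equation $F$ with $\beta=1$ exists. We know that $e\geq2$. Suppose first that $e\geq4$. Then $F=W_0-zh$, where $W_0$ is a Weierstrass equation over $\OO[u,v]$ and $h\in\OO[u,v,x]$ is a form of degree $6-e$. So
\[
\pi F=\pi W_0-qh
\]
is a hypersurface presentation. By Lemma \ref{lem:optimal}, $\bar h$ is nonzero and has no linear factor. Hence $e=6$ or $e=4$. If $e=6$, then $U_k=\AA^2_{k'}$. The presentation is prime and $U$ is regular.

Let $e=4$, and write $h=\lambda x+h_2(u,v)$. If $\pi\mid\lambda$, then $\bar h_2$ is irreducible, and $zh=(\lambda/\pi)qx+q\cdot h_2/\pi$. So $F$ belongs to the point of degree two defined by $h_2$, contrary to the choice of $e$. Hence $\lambda$ is a unit, and we may assume that $h=\lambda x$. Rescaling with $w_x=1$ gives a presentation with reduction
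\[
y^2+\bar a_3y-\bar a_6-\bar\lambda\bar qx ,
\]
where the $a_i$ now belong to $W_0$. This polynomial is irreducible, so the presentation is prime.

The surface $U_k$ is smooth where $\bar q\neq0$. Any other point lies over one of finitely many closed points of $\Spec k[t,y]$, with regular parameters $\bar q,\phi$. Write $y^2+\bar a_3y-\bar a_6=g_1\bar q+g_2\phi$ there. The equation becomes $(g_1-\bar\lambda x)\bar q+g_2\phi$. At a singular point both $\psi=g_1-\bar\lambda x$ and $g_2$ vanish. So there are only finitely many singular points, and $\bar q,\phi,\psi$ are regular parameters at each of them. The quadratic part contains $\psi\bar q$ but not $\psi^2$, so it has type A. Hence $U_k$ is normal and canonical by Lemma \ref{lem:ADE}. Theorem \ref{thm:inversion}, with $S=U_k$, shows that $U$ is terminal.

\subsection{Proof of Lemma \ref{lem:critical}: points of degree two and three}

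Let $e\in\{2,3\}$. We consider presentations $(\pi z-q,F)$ given by $q$-equations, with $\beta=1$ if $e=3$. The special fiber $U_k$ lies in the chart $u\neq0$, which is the hypersurface $F=0$ in $\Spec T[x,y]$. Expanding in the basis $t^iz^j$, we write
\[
F=y^2+L(x,z)y-C(x,z)
\]
with coefficients in $\OO[t]$, where $\deg L\leq1$ and $\deg C\leq3$ in $x,z$. The cubic part $C_3$ of $C$ has coefficients in $\OO$.

We have $\bar C_3\neq0$. For $e=3$ this is clear. For $e=2$ it follows from Lemma \ref{lem:optimal}, because the presentation \eqref{eq:eliminate} reduces to $-\bar C_3(x,\bar q)$. Since $3$ is odd, $\bar F\in k'[x,y,z]$ is irreducible. The term $y^2$ gives $\dim Z_k\leq 1$. So all these presentations are prime. Let $\zeta$ be the generic point of $\Spec k'[z]\subset\Spec T$.

\medskip
\emph{Step 1. If $U$ has a singular point over $\zeta$, then $e=2$, and after a translation with $\gamma_i\in T_i$ we have $a_3,a_4\in\pi T$ and $a_6\in\pi^2T$.}

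Homogenize $\bar F$ over $k'$ with the variable $u$, and apply Lemma \ref{lem:double} to $k'[u,x,z]$, with degrees $1,2,e$. The singular point is $(g,y-A)$, where $g$ involves $x$. If $e=2$, then $g$ has degree two, as forms of odd degree are divisible by $u$. If $e=3$, then $g$ divides $\bar F|_{y=A}$, so it is monic in $x$ up to a scalar and again has degree two. Hence the point is given by
\[
x=\rho=\rho_1z+\rho_0,\qquad y=\sigma=\sigma_1z+\sigma_0,
\]
with $\rho_i,\sigma_i\in k'$, and $\rho_1=0$ if $e=3$. Lift these coefficients to polynomials in $\OO[t]$ of degree less than $e$, lifting elements of $k$ to constants. After the translation $(0,\rho,\sigma)$ we have $a_3,a_4\in\pi T$ and $a_6\in\pi^2T$. It remains to see whether $\rho\in T_2$ and $\sigma\in T_3$.

Let $e=3$. The coefficient of $z^2$ in $\bar F(\rho,\sigma)=0$ gives a monic quadratic equation for $\bar\sigma_1$ over $k$. As $[k':k]=3$, we get $\bar\sigma_1\in k$. So $\rho\in T_2$ and $\sigma\in T_3$, and the translate is a $q$-equation. By \eqref{eq:denominator} it contradicts \eqref{eq:notintegral}.

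Let $e=2$. Then $\sigma\in T_3$, and we have to show that $\bar\rho_1\in k$. Since $F(\rho,\sigma)\in\pi^2T$, we have
\[
\pi^3F(\rho,\sigma)\in\OO[t]\cap\pi^5T=(\pi,q)^5 .
\]
The reduction of this element in $k[t]$ is $-\bar q^3\bar C_3(\bar\rho_1(t),1)$. So $\bar q^2$ divides $\bar C_3(\bar\rho_1(t),1)$, which has degree at most three and therefore vanishes. As $\bar C_3\neq0$, the polynomial $\bar\rho_1(t)$ is constant.

\medskip
\emph{Step 2. If $\beta=1$, then $F$ is minimal for $\ord_\n$, for every maximal ideal $\n$ of $T$ containing $\pi$.}

Suppose not. Let $\n$ correspond to the irreducible polynomial $h\in k'[z]$, of degree $f$. By Lemma \ref{lem:translation} (ii) there is a translation $\gamma$ over $T_\n$ with $\ord_\n(F^\gamma)\geq1$.

We first work modulo $\pi$; degrees now refer to $z$. Composing $\bar\gamma$ with a translation of $h$-adic valuation at least one, we can make $\bar\gamma_i$ a polynomial of degree less than $if$. Since $\deg\bar a_j\leq j/2$, the $i$th coefficient of $\bar F^{\bar\gamma}$ then has degree less than $if$. It is divisible by $h^i$, so it vanishes. Thus $\bar F^{\bar\gamma}=W_\infty$. By Lemma \ref{lem:translation} (i) we have $\deg\bar\gamma_i\leq i/2$.

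Let $F_1$ be any translate of $F$ over $T$ with reduction $W_\infty$, and write its coefficients as $a_i=\pi b_i$. There is a translation $\epsilon$ over $T_\n$ with $\ord_\n(F_1^\epsilon)\geq1$. By Lemma \ref{lem:translation} (i), $\ord_h(\bar\epsilon)\geq1$. Composing $\epsilon$ with a lift of $\bar\epsilon^{-1}$ of $\n$-adic order at least one, we may assume that $\epsilon_i=\pi\epsilon_i'$. By \eqref{eq:formulas}, $\epsilon$ does not change $a_4$ and $a_6$ modulo $\pi^2$. Hence
\begin{equation}\label{eq:divisible}
h^3\mid\bar b_4,\qquad h^5\mid\bar b_6 .
\end{equation}

We use this for two choices of $F_1$. For the first, lift the above $\bar\gamma$ so that $\gamma_2,\gamma_3\in\OO[t]+\OO[t]z$. Then $\pi^4b_6=-\pi^3F(\gamma_2,\gamma_3)$ lies in $\OO[t]$, so $\deg\bar b_6\leq4$. By \eqref{eq:divisible}, $\bar b_6=0$. Hence $U$ is singular over $\zeta$, and Step 1 gives $e=2$.

For the second choice, we first apply the translation of Step 1. It moves the cusp of $\bar F$ to the origin. The slope of its tangent lies in $k'$, so it lifts to $T_1$. After a further translation $(\gamma_1,0,0)$ we obtain a $q$-equation $F_1$ with $b_i\in T_i$ and $a_6=\pi^2c_6$, where $c_6\in T_6$. Now $\deg\bar b_4\leq2$, so $a_4\in\pi^2T_4$ by \eqref{eq:divisible}. By \eqref{eq:formulas},
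\[
a_3^\epsilon\equiv\pi(b_3+2\epsilon_3')\bmod\pi^2,\qquad
a_6^\epsilon\equiv\pi^2(c_6-\epsilon_3'b_3-\epsilon_3'^2)\bmod\pi^3 .
\]
So $\theta=\bar\epsilon_3'$ satisfies
\[
h^2\mid\bar b_3+2\theta,\qquad h^4\mid\bar c_6-\theta\bar b_3-\theta^2 .
\]
Both relations persist if $\theta$ is changed modulo $h^2$. We may therefore take for $\theta$ a polynomial of degree less than $2f$. Since $\deg\bar b_3\leq1$ and $\deg\bar c_6\leq3$, the second expression has degree less than $4f$. Hence $\bar c_6=\theta^2+\theta\bar b_3$. This forces $\deg\theta\leq1$, and so $\deg\bar c_6\leq2$. Therefore $a_6=\pi^2c_6$ lies in $\OO[t]$. The other coefficients of $F_1$ lie in $\OO[t]$ by \eqref{eq:denominator}. This contradicts \eqref{eq:notintegral}.

\medskip
\emph{Step 3. Conclusion.}

Start with a $q$-equation with $\beta=1$, and let $U^0$ be its open set. By Step 2 and Lemma \ref{lem:weierstrass}, $\delta_\Lambda(E)>0$ for every $E$ over $U^0$ which lies over a closed point of $\Spec k'[z]$. As long as $U$ is singular over $\zeta$, we translate as in Step 1 and rescale with $w_x=w_y=1$ and $\mu_F=2$. This gives a $q$-equation with a larger ring, and the new $U$ maps to the old one. By Lemma \ref{lem:ACC} the process stops. The final $U$ is regular over $\zeta$ and on the generic fiber. All divisors over the remaining points have discrepancy $\delta_\Lambda(E)>0$. So $U$ is terminal. This proves Lemma \ref{lem:critical} and Theorem \ref{thm:main} (i). \qed

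\section{Higher degree}\label{sec:higher}

From now on $k$ is algebraically closed. We prove Theorem \ref{thm:main} (ii), first for $d=2,3$ and then by induction on $d$.

\subsection{Degrees two and three}

\begin{lemma}\label{lem:23}
Let $d\in\{2,3\}$, and let $\X$ be given by a monic presentation with optimal lattice. Then $\X$ is normal and canonical, and $a(E,\X)>0$ if the center of $E$ is a closed point.
\end{lemma}

\begin{proof}
Here $Z$ is empty. For $d=3$ the cubic $\bar F$ is irreducible by Lemma \ref{lem:optimal}, so $\X$ is normal. If $d=2$ and $\X$ is not normal, then $F\in(\pi,y)^2$ after a change of $y$. This contradicts the same lemma.

It remains to exclude alternative (ii) of Lemma \ref{lem:cDV} at a closed point $P$. Set one generator of degree one equal to $1$, and center the other three generators at $P$. We call an $\OO$-linear combination of these three and $\pi$ \emph{linear}. Let $p_1,\dots,p_4$ be the parameters, ordered by weight. The weighted filtration does not change if a parameter is altered by terms of at least its own weight. So we may assume that the parameters of weight at most two are linear. A parameter of weight three may be taken of the form $p_4=\ell+g(p_1,p_2)$, with $\ell$ linear and $g$ a quadratic form over $\OO$.

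If $\pi$ is a parameter of weight one and the other parameters come from a graded coordinate change, then \eqref{eq:weights} holds with $\mu=\sum w_i$. Some generator of degree one has positive weight, and this contradicts Lemma \ref{lem:optimal}.

Let $d=2$, with affine coordinates $x_0,x_1,y$. The quadratic part of $F$ contains $y^2$. So the weights are not $(1,1,1,1)$, the quadratic part is a multiple of $p_4^2$, and the linear part of $p_4$ involves $y$. We may therefore assume that $p_1,p_2,p_3$ are $\pi,x_0,x_1$ in some order and that $p_4=y$. The only case left is that of weights $(1,1,2,3)$ with $p_3=\pi$. For degree reasons we then have
\[
F\equiv y^2+\pi g_4(x_0,x_1)\bmod(\pi y,\pi^2),
\]
with $g_4$ a quartic form. As $k$ is algebraically closed, we may assume that $x_0\mid\bar g_4$. Then $F\in(\pi,x_0,y)^2$, contrary to Lemma \ref{lem:optimal}.

Let $d=3$. After a triangular change, $\pi$ is one of the linear parameters or is equal to $\ell$. The weights $(1,1,1,1)$ are excluded by the above, so $F$ has multiplicity two at $P$. For the weights $(1,1,1,2)$ we must have $p_4=\pi$. Then $\bar F$ vanishes to order four, which is impossible.

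Consider the weights $(1,1,2,3)$. The restriction of $F$ to the linear space $\pi=p_3=\ell=0$ is a polynomial of degree at most three. Up to terms of order five it is a unit times $g^2$. So $g$ vanishes on this space, and we can take $p_4$ linear. Again $\pi$ cannot have weight one. If $p_3=\pi$, then $\bar F$ is divisible by $\bar p_4^2$. If $p_4=\pi$, then $\bar F$ is a multiple of $\bar p_3^3$. Both contradict the irreducibility of $\bar F$.
\end{proof}

For $d=2$ the map $\varphi:\X\to\PP(\Lambda)$ is finite. So Lemma \ref{lem:23} gives Condition \ref{cond}, and Proposition \ref{prop:tate} gives a standard model.

For $d=3$, suppose that $\X$ is singular along a curve. The integral cubic surface $\X_k$ is then singular along this curve, which is therefore a line. So $F\in(\pi,x_0,x_1)^2$ in suitable coordinates, contrary to Lemma \ref{lem:optimal}. Hence the singularities of $\X$ are isolated, and $\X$ is a standard model by Lemma \ref{lem:23}.

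\subsection{Unprojection}

We use the Kustin--Miller theorem in the form of \cite[Theorem 1.5]{PR}. Let $R$ be a Gorenstein local domain and $I$ an ideal of codimension one such that $R/I$ is Gorenstein. Let $\sigma$ generate the cyclic module $\Hom_R(I,R)/R\cong\omega_{R/I}$. Then the ring
\[
R'=R[S]/(Sf-\sigma(f)\mid f\in I)
\]
is Gorenstein. By localizing at the homogeneous maximal ideal, the theorem applies to graded $\OO$-algebras as well.

The following proposition completes the proof of Theorem \ref{thm:main}.

\begin{proposition}
If $d\geq3$, then $X$ has a standard model $\Proj R$, where $R\subset R(X)$ is Gorenstein and generated by a lattice $\Lambda\subset R(X)_1$, and where $1/s$ generates the canonical sheaf on the chart $s\neq0$, for all $s\in\Lambda$.
\end{proposition}

\begin{proof}
We have just proved this for $d=3$, so let $d\geq4$. The field $K$ is $C_1$ \cite{Lang}, and a smooth projective geometrically rational surface over a $C_1$ field has a rational point \cite[Theorem IV.6.8]{Kollar96}. As $K$ is complete, $X(K)$ is Zariski dense. Choose $P\in X(K)$ outside the exceptional curves. Its blow-up $Y$ is a del Pezzo surface of degree $d-1$, with exceptional line $\ell$, and $R(Y)\subset R(X)$. Let $\Y=\Proj R$ be a model of $Y$ as in the statement, with lattice $\Lambda$.

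Let $I\subset R$ be the ideal of the closure of $\ell$. Then $R/I$ is a polynomial ring $\OO[s_0,s_1]$. Since $\omega_R\cong R(-1)$ and $\omega_{R/I}\cong(R/I)(-2)$, we can take $\sigma$ homogeneous of degree one. It is a section of $-K_Y+\ell$ which does not come from $-K_Y$, that is, a section of $-K_X$ which does not vanish at $P$. So $S\mapsto\sigma$ defines a surjection $R'\otimes K\to R(X)$.

The $\OO$-module $R'_n$ is generated by $R_n$ and the $\binom{n+1}2$ monomials of degree $n$ in $S,s_0,s_1$ which are divisible by $S$. The number of these generators is $1+d\binom{n+1}{2}=\dim R(X)_n$. Hence $R'$ is a subring of $R(X)$, generated by $\Lambda'=\Lambda\oplus\OO\sigma$. It is Gorenstein by the theorem above.

Put $\X=\Proj R'$. We have $\omega_{R'}\cong R'(-1)$, as one sees on the generic fiber. So there is $c\in K^\times$ such that $c/s$ generates $\omega_\X$ on the chart $s\neq0$, for all $s\in\Lambda'$. For $f\in I_1$ not divisible by $\pi$ we have $R[1/f]=R'[1/f]$. Thus $\X$ and $\Y$ share an open subset containing the generic point of $\Y_k$. In particular, $c$ is a unit.

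Let $E\neq\Y_k$ be any divisor with center in the special fiber. Since $\Lambda\subset\Lambda'$ and $\Y$ is terminal,
\[
\delta_{\Lambda'}(E)\geq\delta_\Lambda(E)=a(E,\Y)>0 .
\]
On the other hand, prime divisors on the normalization of $\X$ have $\delta_{\Lambda'}\leq0$. So $\X_k$ has only one component, the one corresponding to $\Y_k$. It is generically reduced and Cohen--Macaulay, hence integral, and $\X$ is normal. Finally $a(E,\X)=\delta_{\Lambda'}(E)$, so $\X$ is terminal.
\end{proof}

\end{document}
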